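\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\h}{\hbar}
\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\col}{\operatorname{col}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\sN}{\mathsf N}
\newcommand{\bo}{{\boldsymbol\omega}}
\newcommand{\bu}{\mathbf u}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{{\sc Theorem}}
\newtheorem{prop}[equation]{{\sc Proposition}}
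\newtheorem{lem}[equation]{{\sc Lemma}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\title[Strong scarring of eigenfunctions]{Strong scarring of eigenfunctions\\
on negatively curved manifolds of class $C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $k\geq2$ and every $n\geq 28k+120$ we construct a closed $n$-dimensional
manifold with a $C^k$ metric of strictly negative sectional curvature, smooth outside
a finite set, on which quantum unique ergodicity fails. A sequence of Laplace
eigenfunctions concentrates on a compact set of dimension at most $5$, and puts a
weight as close to $1$ as we wish on one closed geodesic. The statement of the
Rudnick--Sarnak conjecture is thus false in every class of finite differentiability.
The eigenfunctions are carried by a chain of horseshoes, along which the wave
propagation reproduces $n-1$ quantum cat maps of short period.
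\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed $n$-dimensional manifold of negative sectional curvature.
Every geodesic is unstable, and a basic problem of quantum chaos is to decide how far
the eigenfunctions
$$
-h_j^2\Delta_g\phi_j=\phi_j,\qquad \|\phi_j\|_{L^2}=1,\qquad h_j\to0,
$$
can localize in spite of this instability. Localization is described by
\emph{semiclassical measures}, the limits $\mu_{sc}$ of the functionals
$a\mapsto\la\Op_{h_j}(a)\phi_j,\phi_j\ra$ along subsequences. They are probability
measures on $S^*M$, invariant under the geodesic flow.

By the quantum ergodicity theorem \cite{Sch74,CdV85,Zel87}, the limit is the Liouville
measure along a subsequence of density one. Rudnick and Sarnak \cite{RS94} conjectured
that no other limit occurs. This is quantum unique ergodicity (QUE). It would fail in
the presence of a \emph{strong scar}, that is, a closed geodesic $\gamma$ with
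$\mu_{sc}(\gamma)>0$ (we count both orientations of $\gamma$). This is an extreme form
of the enhancements observed by Heller \cite{H84}. We know of no published example of a
closed negatively curved manifold on which QUE fails; see the survey \cite{N26}.

Strong scars do occur for approximate eigenfunctions. Extending work of Brooks
\cite{Br15}, Eswarathasan and Nonnenmacher proved the following.

\begin{theo}\cite{EN17}\label{t:EN}
Let $\gamma$ be a hyperbolic closed geodesic on a smooth closed surface. For each small
$\epsilon>0$ there are normalized states $u_h$ and energies $E_h\to1$ with
$\|(-h^2\Delta-E_h)u_h\|\leq\epsilon h/|\log h|$, whose semiclassical measures give
$\gamma$ a weight at least $c_\gamma\epsilon$.
\end{theo}

A spectral window of this width typically contains a great many eigenvalues, and the
weight tends to zero with $\epsilon$. So the theorem leaves open the question which
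motivated it: can true eigenfunctions scar? We show that they can, for metrics of any
prescribed finite smoothness.

\begin{theo}\label{t:main}
Let $k\geq2$, $n\geq28k+120$ and $\vartheta>0$. There exist a closed $n$-dimensional
manifold $M$, a $C^k$ metric $g$ on $M$ of strictly negative sectional curvature, a
closed geodesic $\gamma$, and a sequence of eigenfunctions of $\Delta_g$ with
semiclassical measure $\mu_{sc}$, such that:
\begin{enumerate}
\item[(i)] $g$ is $C^\infty$ outside a finite set;
\item[(ii)] $\mu_{sc}(\gamma)\geq1-\vartheta$;
\item[(iii)] the support of $\mu_{sc}$ has Hausdorff dimension at most $5$.
\end{enumerate}
The metric $g$ can be taken conformal, and arbitrarily $C^k$-close, to a fixed smooth
negatively curved metric $g_0$.
\end{theo}

In particular the mass of these eigenfunctions tends to zero outside any neighbourhood
of a closed set of measure zero. Hence the Schr\"odinger equation on $(M,g)$ fails to be
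observable from some open sets of almost full volume.

The main step replaces the logarithmic width in Theorem~\ref{t:EN} by an arbitrary
power of $h$.

\begin{prop}\label{p:main}
For $k,n$ as above there are a smooth closed negatively curved $n$-manifold $(M,g_0)$, a
compact set $\Sigma\subset M$ of dimension at most $5$, and a sequence $h\to0$ with the
following property. For every $N$ there are smooth real potentials $V_h$ with
$\|V_h\|_{C^k}\to0$ and normalized states $u_h$ such that
$$
\|(-h^2\Delta_{g_0}+V_h-1)u_h\|=\cO(h^N),
$$
and $u_h=\cO(h^N)$ outside any neighbourhood of $\Sigma$.
\end{prop}

\begin{rem}
The conjecture of \cite{RS94} concerns $C^\infty$ metrics, and we do not settle it. Our
dimension grows linearly with $k$, and the method gives nothing for $k=\infty$ or for
surfaces. Theorem~\ref{t:main} does show that a proof of the conjecture valid in all
dimensions cannot rely on a bounded number of derivatives of the metric.
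\end{rem}

\subsection{Discussion of related results}
QUE is known for Hecke eigenfunctions on compact congruence surfaces \cite{Lin06}. On
smooth negatively curved manifolds, semiclassical measures have positive entropy
\cite{An08,AN07}, so a closed geodesic cannot carry all the mass. On smooth negatively
curved surfaces they have full support \cite{DJ18,DJN22}. Property (iii) shows that the
latter statement has no analogue for $C^k$ metrics in high dimension. The quasimodes of
Theorem~\ref{t:EN} were extended to hyperbolic manifolds in \cite{ES18}.

The known failures of QUE occur in other settings. Hassell \cite{Has10} proved that it
fails for almost every stadium billiard, by means of the neutral bouncing ball orbits.
Faure, Nonnenmacher and De Bi\`evre \cite{FND03} found strong scars for quantum cat maps,
using the values of $\h$ for which the quantum period is only of order $|\log\h|$
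\cite{BDB00}. Their mechanism is algebraic, and our task is to realize it inside a
geodesic flow.

We use several further ideas from the literature. The control of jets of Poincar\'e maps
by the metric goes back to Klingenberg and Takens \cite{KT72}, and osculating metrics
are a classical tool of Finsler geometry. We smooth branched covers as Gromov and
Thurston do \cite{GT87}, and attach $2$-convex handles as in \cite{Sha87}. Extension
and gluing results close to those of \S\ref{s:close} appear in \cite{CEG,WZ26}. The
passage from quasimodes to eigenfunctions uses the variation of eigenvalues, as in
\cite{Has10}.

\subsection{Outline of the proof}
A wave travelling near a geodesic has $d=n-1$ transverse degrees of freedom, which we
call \emph{modes}. Each mode will carry its own copy of a quantum cat map.

1) \textbf{A periodic state.} We normalize the period of the cat map to $2m$ and
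construct a state which is microlocalized at the origin for about half of the time. In
the other half it is spread out, but returns to the origin after each unit of time
(\S\ref{s:cat}). Between two visits to the origin, the state consists of well separated
pieces, each following one homoclinic excursion.

2) \textbf{Emulation by horseshoes.} We build a smooth negatively curved manifold
containing a cycle of horseshoes with affine branches
(\S\S\ref{s:tubes}--\ref{s:manifold}). In each horseshoe one mode follows the cat map,
while the others are almost frozen. A horseshoe is totally disconnected and the torus is
not. So a second mode, the \emph{control}, has to steer each piece into the right branch.

3) \textbf{Writing and erasing.} A potential reads the pieces at a scale $\delta$ and
displaces the control mode by $\cO(\delta^{k+1})$. Such a potential is small in $C^k$
(\S\ref{s:gates}). The flow amplifies the displacement, which then steers the excursion.
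Afterwards a second potential erases the record left in the control mode, so that the
pieces can interfere. The control mode must spend a time $\cO(k)$ near the origin for
this, but it can steer many modes at that one cost. When $d$ is a large multiple of $k$,
all modes can therefore complete their period (\S\ref{s:schedule}). This gives
Proposition~\ref{p:main} (\S\ref{s:quasi}).

4) \textbf{Eigenfunctions.} We turn the potentials into conformal factors and add them
up along a sparse sequence of $h$. A further very small perturbation produces true
eigenfunctions, and a flux count gives the weight of the scar (\S\ref{s:eigen}).

\medskip
Throughout we set
\begin{equation}\label{e:const}
K=k+1,\qquad m=4K+12\geq24,\qquad d=n-1\geq7(m+1),\qquad \eps=\frac1{1000Kdm}.
\end{equation}
The remaining constants are chosen in the order $\mu,\,q,\,K_0,\,q_0,\,r$, and then
$\h\to0$.

\section{Semiclassical preliminaries}

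For $\delta=\delta(\h)\in(0,1]$, let $S_\delta$ be the class of smooth functions with
$|\partial^\alpha a|\leq C_\alpha\delta^{-|\alpha|}$. We write $\Op$ for the $\h$-Weyl
quantization. If $\delta\geq\h^{2/5}$, then the composition formula, the sharp G\aa rding
inequality and Egorov's theorem for a fixed Fourier integral operator hold in $S_\delta$,
with expansions in powers of $\h\delta^{-2}$ \cite{Z12,DG14}. A function \emph{vanishes
to order $l$} on a set if its derivatives of order less than $l$ vanish there.

A polynomially bounded family of states $v$ is \emph{concentrated in} $X\subset\R^{2d}$
if $\Op(a)v=\cO(\h^\infty)$ whenever $a\in S_{\h^{1/3}}$ is supported at distance at
least $\h^{1/3}$ from $X$. (For periodic distributions we take $a$ of bounded support.)
This property is transported by fixed Fourier integral operators and by quantized affine
maps of norm at most $\h^{-1/20}$, provided the image of $X$ is enlarged by $\h^{1/4}$.
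That is far below all the scales we use, and we shall not mention it again.

For $z=(x,\xi)$ let $[z,z']=\xi\cdot x'-x\cdot\xi'$. The translation operator $T(z)$ has
symbol $e^{i[z,\cdot]/\h}$, and $T(z)T(z')=e^{i[z,z']/2\h}T(z+z')$. A positive diagonal
matrix $D$ acts on phase space by $(x,\xi)\mapsto(Dx,D^{-1}\xi)$, and on $L^2(\R^d)$ by
the unitary dilation $\widehat D$. If $F(z)=D(z-z_0)$ we put $\widehat F=\widehat DT(-z_0)$.

Let $P=-h^2\Delta-1$, with $h/\h$ constant. Along a bundle of trajectories, $P$ is
conjugated to $\h D_{x_0}$ by a microlocally unitary Fourier integral operator. So the
microlocal solutions of $Pu=\cO(\h^\infty)$ near a transversal section with Darboux
coordinates are parametrized by their \emph{data} $v\in L^2(\R^d)$. The mass of $u$ per
unit length is a constant multiple of $\|v\|^2$. The data on two sections are related by a
\emph{transfer operator}, a microlocally unitary Fourier integral operator quantizing the
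Poincar\'e map. See \cite[\S\S3--4]{SZ02}.

\begin{lem}\label{l:exp}
Let $\h^{1/3}\leq\delta\leq\h^c$, with $c>0$.

{\rm(a)} Suppose that a Poincar\'e map equals $F(z)+\cO(\dist(z,Z)^{K_0})$ near a box,
where $F$ is as above, $Z$ is a coordinate subspace and $\delta^{K_0}\leq\h$. Then,
microlocally on the part of the box within $\delta$ of $Z$, the transfer operator equals
$\widehat Fe^{i\Op(\beta)}$ with $\beta\in S_\delta$ real.

{\rm(b)} A product of $\cO(|\log\h|)$ operators $e^{i\Op(\beta_i)}$, with $\beta_i$ real
and bounded in $S_\delta$, equals $e^{i\Op(\beta)}+\cO(\h^\infty)$ with
$\beta\in|\log\h|S_\delta$ real.
\end{lem}

\begin{proof}
(a) After composition with $F^{-1}$, the map has a generating function $x\cdot\xi+s$ near
$Z$, with $s=\mathrm{const}+\cO(\dist(z,Z)^{K_0})$. The corresponding operator is the left
quantization of $e^{is/\h}$ times a classical elliptic symbol. On the given region
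$(s-\mathrm{const})/\h\in S_\delta$. We take the logarithm of the principal symbol and
correct it order by order. Unitarity makes each term of $\beta$ real.

(b) This is the Campbell--Hausdorff expansion. Each commutator gains $\h\delta^{-2}$ and
loses at most a factor $|\log\h|$.
\end{proof}

\section{A cat map state which often returns to the origin}\label{s:cat}

In this section there is one degree of freedom. Let
$A_*=\left(\begin{smallmatrix}2&1\\3&2\end{smallmatrix}\right)$, with eigenvalue
$\mu_*=2+\sqrt3$. In symplectic coordinates which diagonalize $A_*$, the lattice $\Z^2$
becomes a lattice $\cL$. The form $x\xi$ is proportional to an integral form with no
rational zero, so
\begin{equation}\label{e:dioph}
|\omega_x\omega_\xi|\geq c_*>0\qquad\text{for }\omega\in\cL\setminus0 .
\end{equation}
Fix $R$ such that every square of side $R/2$ meets $\cL$, and an integer $Q$ with
$c_*Q^2\geq1000R^2$. Then fix $A=A_*^{4l_0}=\operatorname{diag}(\mu,\mu^{-1})$ with
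$\mu\geq\max(e^{20},10^5Q^2)$.

Let $\mathsf T$ be a large integer and $t=2l_0\mathsf T$. We have
$A_*^t-A_*^{-t}=u_t(A_*-A_*^{-1})$ with $u_t=(\mu_*^t-\mu_*^{-t})/(\mu_*-\mu_*^{-1})$.
Since $t$ is even, $u_2=4$ divides $u_t$. Thus $\sN=u_t/2$ is even and
\begin{equation}\label{e:period}
A^{\mathsf T}\lambda\equiv\lambda\pmod{2\sN\cL}\qquad\text{for }\lambda\in\cL .
\end{equation}
We measure time by a \emph{clock} $\tau$ which advances by $2m$ in $\mathsf T$ steps, and
we put
$$
\h=\frac1{2\pi\sN},\qquad \zeta=\mu^{-\mathsf T/2m},\qquad
A(\tau)=\operatorname{diag}(\zeta^{-\tau},\zeta^\tau),\qquad\text{so that }\h\asymp\zeta^m .
$$
Clock values are rounded to whole numbers of steps. This only affects constants.

Let $\cH$ be the space of distributions invariant under all $T(\omega)$, $\omega\in\cL$.
It is the range of $\Pi=\sum_\omega T(\omega)$, and has the inner product
$\la\Pi f,\Psi\ra_\cH=\la f,\Psi\ra$. The operators $\widehat A$ and $T(\lambda/\sN)$,
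$\lambda\in\cL$, are unitary on $\cH$. The latter act irreducibly and depend only on
$\lambda$ modulo $2\sN\cL$. By \eqref{e:period}, $\widehat A(2m)$ is therefore a scalar on
$\cH$; compare \cite{BDB00,FND03}.

Put $t_l=l-\frac12$ for $1\leq l\leq m$. We call $\tau$ a \emph{rest time} if, modulo $2m$,
$$
|\tau-t_l|\leq\eps/2\ \text{ for some }l,\qquad\text{or}\qquad
\tau\in[-m+\tfrac18,-\tfrac18]\ \text{ and }\ \dist(\tau,\Z+\tfrac12)\geq3\eps .
$$

\begin{prop}\label{p:cat}
There is an orbit $\Psi(\tau)=\widehat A(\tau)\Psi(0)$ in $\cH$ with the following
properties.

{\rm(i)} At each rest time $\Psi(\tau)=\Pi\varphi(\tau)+\cO(\h^\infty)$, where
$\varphi(\tau)\in L^2(\R)$ is concentrated in $\{|z|\leq C\zeta^{\eps/2}\}$ and
$\|\varphi(\tau)\|=1+\cO(\h^\infty)$.

{\rm(ii)} If $\tau=-m+5+\theta$ with $|\theta|\leq\frac18$, then $\varphi(\tau)$ is
concentrated within $\zeta^{5/4}$ of a finite set $X_-\times X_+$ containing $0$. Distinct
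points of $X_\pm$ are at a distance between $\zeta^{1/2\pm\theta+3\eps}$ and
$\zeta^{1/2\pm\theta-3\eps}$.
\end{prop}

\begin{proof}
Let $\Psi_0(\tau)$ be the orbit such that $\Psi_0(-m/2)$ is the periodized standard
Gaussian. For $\tau\in[-m+\frac18,-\frac18]$ it is the periodization of a Gaussian of
width $\cO(\zeta^{\dist(\tau,\{-m,0\})})$.

Take $\chi_1\geq0$ in $C_c^\infty(\{|z|<1\})$, with $\chi_1(0)=1$ and nonnegative Fourier
transform. Let $\chi$ be the periodization of $\chi_1(z/\zeta^\eps)$. Then
$\Op(\chi)=\sum_\lambda c_\lambda T(\lambda/\sN)$ with $c_\lambda\geq0$,
$\sum c_\lambda=1$ and $c_0\asymp\zeta^{2\eps}$. The terms with
$|\lambda|>\zeta^{-2\eps}$ are $\cO(\h^\infty)$ in total, and we omit them. Apply this
cutoff at all the times $t_l$:
\begin{equation}\label{e:Psi}
\Psi(\tau)=\prod_{l=1}^m\Op\big(\chi\circ A(t_l-\tau)\big)\Psi_0(\tau)
=\sum_{\lambda_1,\dots,\lambda_m}c_{\lambda_1}\cdots c_{\lambda_m}\,
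T(z_1)\cdots T(z_m)\Psi_0(\tau),
\end{equation}
where $z_l=A(\tau-t_l)\lambda_l/\sN$. By \eqref{e:period} we may reduce $\tau-t_l$ modulo
$2m$ to lie in $[-m,m]$. After this reduction,
\begin{equation}\label{e:zl}
|z_l|\leq C\zeta^{\dist(\tau,\;t_l-m+2m\Z)-2\eps}.
\end{equation}

At a rest time in $(-m,0)$ all the $z_l$ are $\cO(\zeta^\eps)$, so $\Psi(\tau)$ is
concentrated within $C\zeta^\eps$ of $\cL$. At $\tau=t_l$ the $l$-th factor localizes
within $\zeta^\eps$ of $\cL$, and the factors on its left translate by
$\cO(\zeta^{1-2\eps})$. Evolving for a time at most $\eps/2$ gives the localization in (i).
We define $\varphi(\tau)$ by a fixed microlocal cutoff near $0$. Then
$\|\varphi(\tau)\|=\|\Psi\|_\cH+\cO(\h^\infty)$.

Next we bound this norm from below. Since $|t_l-t_{l'}|\leq m-1$, the unreduced vectors
satisfy $[z_l,z_{l'}]/\h=\cO(\zeta^{1-4\eps})$. So the product of translations in
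\eqref{e:Psi} is $T(z)+\cO(\zeta^{1-4\eps})$, with $z=\sum z_l$. At $\tau=-m/2$ the reduced
$z$ tends to zero. Hence
$\la\Psi_0,T(z)\Psi_0\ra_\cH=e^{-|z|^2/4\h}+\cO(\h^\infty)$, which is nonnegative up to
$\cO(\h^\infty)$. Keeping only the term $\lambda_1=\dots=\lambda_m=0$, we find
$$
\operatorname{Re}\la\Psi_0,\Psi\ra_\cH\geq c_0^m-C\zeta^{1-4\eps}\geq c\,\zeta^{2m\eps}.
$$
We may therefore normalize $\Psi$ without affecting the $\cO(\h^\infty)$ errors.

In (ii), the two half-integers $t_l-m$ nearest to $\tau$ contribute the translations
$(c\,\zeta^{1/2-\theta}\lambda_x,0)$ and $(0,c'\zeta^{1/2+\theta}\lambda'_\xi)$, with
$c,c'\asymp1$ and $|\lambda|,|\lambda'|\leq\zeta^{-2\eps}$. Their other components, the
remaining translations and the width of the Gaussian are all $\cO(\zeta^{11/8-2\eps})$.
The separation follows from \eqref{e:dioph}.
\end{proof}

Let $\tau<\tau'\leq\tau+1+\eps$ be rest times, and $A'=A(\tau'-\tau)$. We call
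$\omega\in\cL$ a \emph{label} of this excursion if the set
\begin{equation}\label{e:piece}
\{z:\ |z|\leq C\zeta^{\eps/2},\ |A'z-\omega|\leq C\zeta^{\eps/2}\}
\end{equation}
is not empty.

\begin{lem}\label{l:labels}
Modulo $\cO(\h^\infty)$ there are decompositions over the labels
$$
\varphi(\tau)=\sum_\omega\varphi^\omega(\tau),\qquad
\varphi(\tau')=\sum_\omega\varphi^\omega(\tau'),\qquad
\varphi^\omega(\tau')=T(-\omega)\widehat{A'}\varphi^\omega(\tau),
$$
with $\varphi^\omega(\tau)$ concentrated in \eqref{e:piece}. The pieces
$\varphi^\omega(\tau)$ are separated by at least $\zeta^{\tau'-\tau}$ in the variable $x$.
The pieces $\varphi^\omega(\tau')$ are separated by at least $\zeta^{\tau'-\tau}$ in $\xi$.
\end{lem}

\begin{proof}
The difference of two labels has $\xi$-component $\cO(\zeta^{\eps/2})$ and $x$-component
$\cO(\zeta^{\eps/2+\tau-\tau'})$. By \eqref{e:dioph}, its $x$-component is at least
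$c\zeta^{-\eps/2}$ and its $\xi$-component at least $c\zeta^{\tau'-\tau-\eps/2}$. This gives
both separations. By Proposition~\ref{p:cat}(i) at the two times, and the exact Egorov
theorem, $\varphi(\tau)$ is concentrated in the union of the sets \eqref{e:piece}, and
$\varphi(\tau')$ in the union of their images under $z\mapsto A'z-\omega$. Put
$\varphi^\omega(\tau)=\Op(\chi_\omega)\Psi(\tau)$, with $\chi_\omega$ a cutoff to
\eqref{e:piece}. Since $T(\omega)\Psi(\tau')=\Psi(\tau')$, the state
$T(-\omega)\widehat{A'}\varphi^\omega(\tau)$ is the cutoff of $\Psi(\tau')$ to the image set.
\end{proof}

\section{An affine model with $d$ modes}\label{s:schedule}

\subsection{The schedule}
Each mode $j\in\{1,\dots,d\}$ has a phase plane $(x_j,\xi_j)$ and a clock, read modulo
$2m$. A \emph{stage} consists of a \emph{driven} mode $p$, a \emph{control} mode $c\neq p$
and a length $\ell\leq1$. Nominally it advances the clock of $p$ by $\ell$ and leaves the
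other clocks unchanged. There are three kinds of stages.
\begin{itemize}
\item In a \emph{long excursion}, the clock crosses one of the $m+1$ intervals between
consecutive points of $-\frac14,t_1,\dots,t_m,m+\frac14$.
\item In a \emph{short excursion}, it crosses $[t-4\eps,t+4\eps]$ for a half-integer
$t\in(-m,0)$.
\item In an \emph{idle} stage, it stays in $[-m+\frac14,-\frac14]$, at distance at least
$4\eps$ from the half-integers. The control is mode $1$, or mode $2$ if $p=1$.
\end{itemize}

Divide the modes into seven groups $\cG_i$, $i\in\Z/7\Z$, whose sizes differ by at most
one. Each has at least $m+1$ elements. Mode $j$ has the \emph{parking time}
$\theta_j=-m+5+j/(10d)$. The schedule is a periodic sequence of rounds.

In round $i$, let $b$ be the first mode of $\cG_{i+2}$. To \emph{walk} a mode through a
part of $[-m+\frac14,-\frac14]$ means to alternate idle stages and short excursions. Each
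short excursion is performed within a \emph{short block} of three stages: an idle stage of
$b$ of length $10K\eps$, the excursion with control $b$, and another such idle stage of
$b$. Round $i$ proceeds as follows.
\begin{enumerate}
\item Walk each mode of $\cG_i$ to the time $-\frac14$.
\item For $l=1,\dots,m+1$, let $a$ be the $l$-th mode of $\cG_{i+1}$, and perform the
following \emph{long block}. Walk $a$ to $\theta_a+2K$. Let each mode of $\cG_i$ make its
$l$-th long excursion, with control $a$. Walk $a$ to $\theta_a+4K$.
\item Walk each mode $j\in\cG_i$ from $m+\frac14$ to $\theta_j+2m$.
\end{enumerate}
This is consistent. Indeed $\theta_a+4K<-6$. Moreover a round has at most $dm$ short
excursions, so $b$ advances by at most $20Kdm\eps=1/50$. In seven rounds every clock
advances by exactly $2m$. An excursion is called \emph{open} during all the stages of its
block.

After every seventh round we insert a \emph{pause}, a stage with $p=2$, $c=1$ and no
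nominal effect. We index the stages by $s\in\Z/S\Z$, the pause being $s=0$, and count the
pause with the round which follows it.

Let $Z_s$ be the four-dimensional phase space of the driven and control modes of stage $s$.
If $s$ belongs to round $i$, let $\tZ_s\supset Z_s$ be the phase space of the modes in
$\{1,2\}\cup\cG_i\cup\cG_{i+1}\cup\cG_{i+2}$. Then
$\dim\tZ_s\leq6\lfloor d/7\rfloor+10<d$. All the modes outside $\tZ_s$ are at their parking
times.

\subsection{Affine branches}
Let $q$ be a large even integer, $\Lambda=\mu^q$ and $w=R\Lambda^{-1/2}$. The set of
\emph{digits} is $\cD=\{e\in\cL:|e_x|,|e_\xi|\leq\Lambda w/2\}$. Number the classes of
$\cL/Q\cL$ from $0$ to $Q^2-1$, starting with the class of $0$. Let $\col(e)$, the
\emph{colour}, be the number of the class of $e$. The \emph{letters} of a stage are the
digits and two symbols $\inn,\out$. With $\bu_j$ the basis vectors of $\R^d$, put
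\begin{gather*}
a_e=e_x\bu_p+1000w\col(e)\,\bu_c,\qquad b_e=e_\xi\bu_p+1000w\col(e)\,\bu_c\qquad(e\in\cD),\\
a_\out=b_\inn=1000wQ^2\,\bu_c,\qquad a_\inn=b_\out=0 .
\end{gather*}
By \eqref{e:dioph}, two digits of the same colour differ by at least
$c_*Q^2/(\Lambda w)\geq1000w$ in each coordinate. Thus:
\begin{equation}\label{e:sep}
\parbox{0.85\textwidth}{two vectors $a_e$, $e\in\cD\cup\{\out\}$, either differ by at
least $1000w$ in the coordinate $c$, or agree in it and differ by at least $1000w$ in the
coordinate $p$; the same holds for the vectors $b_e$, $e\in\cD\cup\{\inn\}$.}
\end{equation}
The number of colours does not depend on $q$. This is what allows the control mode to be
almost frozen.

Let $D_s$ be diagonal, with entry $\Lambda$ in the mode $p$ and $\mu$ in the others. Define
$$
F_e(z)=D_s\big(z-(a_e,b_e)\big)\quad(e\neq\out),\qquad
F_\out(z)=(\mu I)\big(z-(a_\out,0)\big)
$$
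on the boxes $B_e=\{|x-a_e|_\infty\leq w,\ |\xi|_\infty\leq w\}$. For the pause we keep only
the digit $0$, and take $D_0=\mu^{q_0}I$ with an integer $q_0$ to be chosen in
\S\ref{s:weight}. The digits of stage $s$ generate the horseshoe
$$
\cK_s=\Big\{\Big(\sum_{l\geq0}D_s^{-l}a_{e_l},\,-\sum_{l\geq1}D_s^{-l}b_{e_{-l}}\Big):\
e_l\text{ digits}\Big\}\subset Z_s ,
$$
which lies in the interiors of the boxes. Note that $\cK_0=\{0\}$.

Let $\nu\to\infty$ through integers for which $N_s=\ell_s\nu/q$ and $N_0=\nu/(qq_0)$ are
integers. Stage $s$ will apply a word $\inn,e_1,\dots,e_{N_s-1},\out$. For $s\neq0$ its
linear part is $A^{qN_s+1}$ in the driven mode and $A^{N_s+1}$ in the others. In one cycle,
every mode therefore makes the same number of steps,
$$
\mathsf T=2m\nu+(d-1)\,2m\nu/q+\nu/q+S .
$$
This is the $\mathsf T$ that we use in \S\ref{s:cat}. Let $\tau_j(s)$ be the actual clock of
mode $j$ at the beginning of stage $s$. It differs from the nominal one by $\cO(1/q)+o(1)$,
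with a constant depending only on $k,n$. We fix $q\geq100/\eps$ so that the difference is
less than $\eps/10$. Then every clock is at a rest time, except during its own excursions.

In idle stages and in the pause, all the digits are $0$. For an excursion, the digits depend
on the label $\omega$, as follows. Choose $z$ in the set \eqref{e:piece}. The box
$\{|x|\leq\Lambda w/4,\ |\xi|\leq w/4\}$ is the image under $A^{q/2}$ of a square of side
$R/2$. So it contains a point $z_i\equiv A^{qi}z\pmod\cL$ for each $1\leq i\leq N_s$. During
the first and the last $\eps/4$ units of the excursion, we take the representative of size
$\cO(\zeta^{\eps/4})$. Put $e_i=z_i-A^{-q}z_{i+1}$. Then $e_i\in\cD$, and the
$x$-components of $z_i$ and $e_i$ differ by at most $w/4$. The digits vanish during the
first and the last $\eps/4$ units. In the driven mode, the word acts by
$z'\mapsto A^{qN_s+1}z'-\omega$.

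\subsection{The states of the model}
The translations in the control modes displace the cat map states. Consider one mode, and
let $d_i\geq\mu$ be its expansion at the $i$-th letter of the bi-infinite schedule. A
translation by $-(a,b)$ at the letter $i_0$ has the \emph{response}
\begin{equation}\label{e:resp}
\Big(\frac a{d_i\cdots d_{i_0-1}},\,0\Big)\quad(i\leq i_0),\qquad
\Big(0,\,-\frac b{d_{i_0}\cdots d_{i-1}}\Big)\quad(i>i_0).
\end{equation}
This is the bounded orbit which absorbs that translation. Let $\bar y$ be the sum of the
responses to all the letters $\inn$ and $\out$. It is periodic. For an excursion with label
$\omega$, let $y^\omega$ be the sum of the responses to the colours of its digits.

Let $\bo$ be a choice of labels for the excursions open during stage $s$. Put
$y^\bo=\bar y+\sum_{\omega\in\bo}y^\omega$, and let $y_s^\bo$ be its value at the beginning
of the stage. The state
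$$
\Phi_s=\bigotimes_{j=1}^d\varphi(\tau_j(s))
$$
splits into pieces $\Phi_s^\bo$ by Lemma~\ref{l:labels}. Indeed, while an excursion is open
but not in progress, its driven mode is merely dilated. Let $F_{s,\bo}$ be the affine map
given by the word of stage $s$. Lemma~\ref{l:labels} and \eqref{e:resp} give
\begin{equation}\label{e:model}
\widehat F_{s,\bo}\,T(y_s^\bo)\Phi_s^\bo
=e^{i\alpha_{s,\bo}}\,T(y_{s+1}^\bo)\Phi_{s+1}^\bo+\cO(\h^\infty),\qquad
\alpha_{s,\bo}\in\R .
\end{equation}
This holds for all $s\in\Z/S\Z$, because $\widehat A(2m)$ is a scalar. We set
$$
\eta=\frac\eps{5q},\qquad\delta_1=\zeta^{9\eps},\qquad\delta_2=\zeta^{11/10},
$$
and call $\delta_1$ the \emph{scale} of a short excursion and $\delta_2$ that of a long one.

\begin{lem}\label{l:model}
The states $T(y_s^\bo)\Phi_s^\bo$ have the following properties. Properties {\rm(b)--(d)}
persist if the excursions open during stage $s-1$ are also taken into account, with any
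subfamily of the displacements $y^\omega$.
\begin{enumerate}
\item[(a)] Before each letter $e$ of the word, the evolved state is concentrated well inside
$B_e$, within $C\zeta^\eta$ of $Z_s$ and within $\zeta^{20\eps}$ of $\tZ_s$. If $e\neq\inn$,
it stays at distance at least $c\zeta^{1/q}$ from $\cK_s$.
\item[(b)] The state itself is concentrated in
$\{c\zeta^{1/q}\leq|z|\leq C\zeta^\eta,\ \dist(z,\tZ_s)\leq\zeta^{20\eps}\}$.
\item[(c)] It is concentrated within $\zeta^{6/5}$ of a union of translates of $\tZ_s$ which
does not depend on $\bo$. If $z,z'$ lie in different translates, then
$|z-z'|\geq\zeta^{7/10}$, and $z-z'$ makes an angle $o(1)$ with a coordinate subspace of
dimension at most $d$.
\item[(d)] Consider an open excursion of scale $\delta$, with driven mode $p$. Pieces with
different labels are separated by at least $3\delta$: in $x_p$ before the excursion, and in
$\xi_p$ after it. At the beginning and at the end of its block, $y^\omega=\cO(\delta^K)$.
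\end{enumerate}
\end{lem}

\begin{proof}
A mode which is not driven expands in one stage by a factor between $\zeta^{-4\eps/q}$ and
$C\zeta^{-1/q}$. During $\eps/4$ units of an excursion it expands by
$\asymp\zeta^{-\eps/4q}$. So by \eqref{e:resp}, the responses to the letters of a stage add
up to $\cO(\zeta^\eta)$ outside that stage.

(a) In the control mode, the responses to all letters except the current one add up to at
most $2000wQ^2/\mu\leq w/50$ in each coordinate. The driven mode of an excursion is within
$o(1)$ of the points $z_i$. All other undisplaced modes are $\cO(\zeta^{\eps/2})$. This gives
the first two claims. A mode outside $\tZ_s$ serves as a control only inside blocks, where
its clock advances by at least $9K\eps$ before and after the excursions. So its displacement
is $\cO(\zeta^{9K\eps})$, and Proposition~\ref{p:cat}(ii) gives the third claim. Finally,
expand $x_c/(1000w)$ in powers of the inverse of the $c$-entry of $D_s$. The letter $\out$
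contributes a coefficient $Q^2$ at a depth less than $N_s$, whereas on $\cK_s$ all the
coefficients are at most $Q^2-1$. This gives the last claim.

(b) Only the lower bound remains. All the responses have $\xi$-components $\leq0$, and the
letter $\inn$ of stage $s-1$ contributes at least $c\zeta^{1/q}\gg\zeta^{\eps/2}$ in absolute
value.

(c) Apply Proposition~\ref{p:cat}(ii) to the modes outside $\tZ_s$. Their displacement does
not depend on the labels. The exponents $\frac12\pm j/(10d)$ differ from each other by at
least $1/(10d)>7\eps$. So in the difference of two translates, one coordinate dominates all
the others by a negative power of $\zeta$. That coordinate is at least $\zeta^{7/10}$, and its
axis and $\tZ_s$ span the required subspace.

(d) Lemma~\ref{l:labels} gives a separation $\zeta^{1+\eps/5}$ in the long case and
$\zeta^{8\eps+\eps/5}$ in the short case. The displacement in the mode $p$ depends on labels
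only when $p$ is the control $a$ of a long block and makes a short excursion. Its clock is
then at distance more than $1/3$ from $\theta_a+2K$. So the part which depends on labels is
$\cO(\zeta^{1/3})\ll\delta_1$. Finally, between an excursion and either end of its block, the
control clock advances by at least $9K\eps$ in the short case and $11K/10$ in the long case.
\end{proof}

\section{Negatively curved tubes}\label{s:tubes}

\subsection{Linear optics}
Write hyperbolic space as $\R\times\R^d$ with the metric $dt^2+e^{2t}|dy|^2$. A unit speed
geodesic along which $t$ eventually increases has an endpoint $y_\infty$ and a conserved
momentum $\pi_y$ dual to $y$. For a small $r>0$ we give it the coordinates
$z=(x,\xi)=(y_\infty,\pi_y)/r$. They are Darboux coordinates for the parameter $\h=h/r^2$.
On bounded sets,
\begin{equation}\label{e:ray}
y(t)/r=x-\tfrac12e^{-2t}\xi+\cO(r^2).
\end{equation}

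Let $D$ be a positive diagonal matrix. Let $S(t)$, $0\leq t\leq L$, be symmetric matrices with
$S'<0$, such that $S=\frac12e^{-2t}$ on $[0,2]$ and $S=\frac12e^{-2(t-L)}D^{-2}$ on $[L-2,L]$.
The \emph{tube} of length $L$ and dilation $D$ is $[0,L]\times\R^d$ with the metric
$$
dt^2+G(t)(dy,dy),\qquad G=-(S')^{-1}.
$$
It is hyperbolic near both ends, in the coordinates $(t,y)$ and $(t-L,Dy)$ respectively. So a
geodesic has initial and final coordinates. The momentum $\pi_y$ is conserved, and therefore
$$
y(t)/r=\pi_t(z)+\cO(r^2),\qquad\pi_t(x,\xi)=x-S(t)\xi .
$$
The \emph{transfer map}, from initial to final coordinates, is $D+\cO(r^2)$.

A tube is \emph{generic} on a closed interval $J\subset(2,L-2)$ if the following holds. The
entries $S_{ij}$, $i\leq j$, are analytic and algebraically independent on $J$. Moreover, for
$t\in J$, the map $\pi_t$ is injective on every coordinate subspace of dimension at most $d$.

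\begin{lem}\label{l:tubes}
There are negatively curved generic tubes

{\rm(a)} of length $20$, with any dilation whose entries are at least $e^{20}$;

{\rm(b)} of length $L_0$ and dilation $\mu^{q_0}I$, with $q_0$ an integer and $L_0/q_0$
arbitrarily large.
\end{lem}

\begin{proof}
Take positive functions $\rho_j$, equal to $1$ on $[0,2]\cup[L-2,L]$, with
$\rho_j''+\rho_j^{-3}>0$. Put $\Theta_j=\int_0^t\rho_j^{-2}$ and
$S=\frac12\operatorname{diag}(e^{-2\Theta_j})$. The metric is $dt^2+\sum f_j^2dy_j^2$ with
$f_j=\rho_je^{\Theta_j}$. We have $f_j''=(\rho_j''+\rho_j^{-3})e^{\Theta_j}>0$, hence also
$f_j'>0$. The curvature operator is diagonal, with the negative entries $-f_j''/f_j$ and
$-f_i'f_j'/(f_if_j)$. The dilation has the entries $e^{\Theta_j(L)}$.

For (a) take $\rho_j=1-\sigma_j\beta$, where $\beta\geq0$ is a bump with maximum $1$ and
$|\beta''|<1$. As $\sigma_j$ runs over $[0,1)$, $\Theta_j(L)$ runs over $[20,\infty)$. For (b)
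let all the $\rho_j$ pass slowly from $1$ to a large constant $\rho_*$, stay there for a long
time, and return slowly. The ratio $L/\Theta_j(L)$ tends to $\rho_*^2$ with the length of the
stay, and we adjust this length so that $\Theta_j(L)\in\Z\log\mu$.

Negative curvature persists under $C^3$-small changes of $S$. On a small interval, replace $S$
by a polynomial approximation plus a small multiple of $(e^{\alpha_{ij}t})$, where the
$\alpha_{ij}$, $i\leq j$, are rationally independent. The entries become algebraically
independent. A generic Lagrangian subspace meets a given subspace of dimension at most $d$
trivially. So each injectivity condition on $\ker\pi_t=\{x=S(t)\xi\}$ fails only at isolated
$t$, and we choose $J$ avoiding these.
\end{proof}

\subsection{An X-ray transform}
Fix a generic tube. Let $Z$ be the phase space of a set of modes, with $\dim Z<d$. Let
$J'\subset J$ be an interval, and $B\subset\R^{2d}$ a ball. We consider maps $Y_t(z)\in\R^d$
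and weights $\varrho(t,z)>0$ which are bounded in $C^\infty(J'\times2B)$, and we put
$$
IV(z)=\int_{J'}V(t,Y_t(z))\,\varrho(t,z)\,dt .
$$

\begin{lem}\label{l:xray}
Let $N\geq1$. Assume that $dY_t$ is close enough to $\pi_t$, and $\varrho$ to a positive
constant. Let $0<\delta\leq1$ and $\cS\subset(z_0+Z)\cap B$. For every real $f\in S_\delta$
there is a real $V\in S_\delta$, supported in $\{t\in J',\ \dist(y,Y_t\cS)\leq\delta\}$, such
that $IV-f$ vanishes to order $N$ on $\cS$. If $f$ vanishes to order $l$ on $\cS$, so does $V$
on $Y_t\cS$. The bounds on $V$ are linear in those on $f$, and uniform in $z_0$, $\cS$ and
$\delta$.
\end{lem}

\begin{proof}
Let $\bar\pi_t:\R^{2d}/Z\to\R^d/\pi_tZ$ be induced by $\pi_t$. We claim that, for each $l$,
the pullbacks of forms of degree $l$ by the maps $\bar\pi_t$, $t\in J'$, span all the forms of
degree $l$ on $\R^{2d}/Z$.

Use the symplectic form to identify $(\R^{2d}/Z)^*$ with the symplectic complement $Z^\perp$.
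The range of $\bar\pi_t^*$ becomes $\ker\pi_t\cap Z^\perp$. If the claim fails, some nonzero
form $\mathsf p$ of degree $l$ on $Z^\perp$ vanishes on all these subspaces. Consider the
Lagrangians $\mathsf L$ such that $\mathsf L\cap Z=0$ and $\mathsf p$ does not vanish on
$\mathsf L\cap Z^\perp$. They form a Zariski open set. This set is not empty: if
$\mathsf L\cap Z=0$ then $\dim(\mathsf L\cap Z^\perp)=d-\dim Z>0$, and the symplectic group of
$Z^\perp$ is transitive on nonzero vectors. By algebraic independence the set contains
$\ker\pi_t$ for some $t\in J'$, a contradiction.

The map $Y_t$ embeds $(z_0+Z)\cap2B$. Near its image use the coordinates $y=Y_t(z')+y'$, with
$z'\in z_0+Z$ and $y'\perp\pi_tZ$. By the claim there are forms $V_i(t,y')$ of degree $l$ in
$y'$, smooth and compactly supported in $t$, such that the normal Taylor terms of degree $l$ of
the functions $IV_i$ form a basis at every $z'$. This holds when $Y_t=\pi_t$ and $\varrho$ is
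constant, and it is an open condition.

Suppose that $f$ vanishes to order $l$ on $\cS$. Its normal Taylor term of degree $l$ has
coefficients $c_i(z')\in\delta^{-l}S_\delta$ in this basis. Multiply $\sum c_i(z')V_i(t,y')$ by
a cutoff in $S_\delta$ which has the required support and equals one near $Y_t\cS$. This gives
$V\in S_\delta$ such that $f-IV\in S_\delta$ vanishes to order $l+1$ on $\cS$. Repeat until
$l=N$.
\end{proof}

\subsection{Prescribing the transfer map}
Divide $J$ into a first half $J_-$ and a second half $J_+$.

\begin{prop}\label{p:tune}
Let $K_0\geq1$, and let $C_r=\mathrm{id}+\cO_{C^\infty}(r^2)$ be symplectic on $2B$. For small
$r$ there is a smooth metric on the tube whose transfer map is
$DC_r(z)+\cO(\dist(z,Z)^{K_0})$ on $B$. It differs from the original metric only on
$\{t\in J_-,\ |y|\leq Cr\}$, and by $\cO(r^2)$ in $C^2$.
\end{prop}

\begin{proof}
In this proof $y$ and $\pi_y$ are divided by $r$. With $t$ as time, geodesics are the
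trajectories of
$$
H=r^{-2}\Big(1-\sqrt{1-r^2G^{-1}(\pi_y,\pi_y)}\Big).
$$
Multiplying the metric by $1-2r^2V(t,y)$ adds $V\cdot(1+\cO(r^2))$ to $H$. In the unscaled
variables it changes the metric by $\cO(\|V\|_{C^2})$ in $C^2$. For a transfer map $\mathcal F$,
let $x\cdot\xi+s$ generate $C_r^{-1}D^{-1}\mathcal F$. Initially $s=\cO(r^2)$. We want $s$ to
vanish to order $K_0+1$ on $Z\cap B$, up to a constant. We work in three disjoint subintervals
of $J_-$.

\emph{Step 1.} A potential $V=\cO(r^2)$ changes $s$ by $\pm IV+\cO(r^4)$. By
Lemma~\ref{l:xray} with $\delta=1$, we can arrange that $s=s_1+s_2$, where $s_1=\cO(r^4)$ and
$s_2=\cO(r^2)$ vanishes to order $3$ on $Z\cap B$.

\emph{Step 2.} Add to $H$ a compactly supported function $H_1(t,y,\pi_y)=\cO(r^4)$ which turns
$s$ into $s_2$. The Hamiltonian $H+H_1$ need not come from a metric. Let $Z_t$ be the image of
$Z\cap B$ under its flow. As $\pi_t$ is injective on $Z$, the set $Z_t$ lies in a smooth graph
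$\pi_y=\pi^0(t,y)$, with bounds uniform in $r$.

In each cotangent space, $H+H_1$ defines a piece of hypersurface close to the unit cosphere.
Write it as $\{\mathsf F=1\}$ with $\mathsf F$ homogeneous of degree one. Take as dual metric
the Hessian of $\mathsf F^2/2$ at the point of this hypersurface over $\pi^0$. The unit cosphere
of this metric osculates the hypersurface there. So its Hamiltonian differs from $H+H_1$ by
$\cO(|\pi_y-\pi^0|^3)$, and the two flows agree to first order along $Z_t$. Hence $s$ now
vanishes to order $3$ on $Z\cap B$, and it is still $\cO(r^2)$.

In the unscaled momenta, $r^2H_1$ has a $2$-jet of size $\cO(r^4)$. So the metric changes by a
function of $(t,y)$ which is $\cO_{C^\infty}(r^4)$. In the unscaled variables this is $\cO(r^2)$
in $C^2$.

\emph{Step 3.} Suppose that $s$ vanishes to order $l\geq3$ on $Z\cap B$. Add a potential
$V=\cO(r^2)$ which vanishes to order $l$ on the projection of $Z_t$. Modulo terms vanishing to
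order $2l-2\geq l+1$, this changes $s$ by $\pm IV$, where $I$ is formed with the current flow.
By Lemma~\ref{l:xray} we can raise the order of vanishing to $l+1$. Finitely many such steps
finish the proof.
\end{proof}

\section{Construction of the smooth manifold}\label{s:manifold}

Fix an integer $K_0\geq(m+1)/\eta$. For each stage $s$ take a tube of dilation $D_s$, the
\emph{trunk}, followed by a tube of dilation $\mu I$, the \emph{link} to the next stage. The
trunk of the pause comes from Lemma~\ref{l:tubes}(b). All the other tubes have length $20$. Each
tube carries a \emph{section} at $t=L-\frac32$, on which we use the final coordinates.

The letter $\inn$ of stage $s$ is to lead from the preceding link to the trunk $s$, a digit from
this trunk to itself, and $\out$ from this trunk to the next link.

\begin{prop}\label{p:manifold}
For small $r$, neighbourhoods of the axes $\{y=0,\ 1\leq t\leq L-1\}$ of these tubes, modified
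over $J_-$, embed isometrically and disjointly in a smooth closed negatively curved manifold
$(M,g_0)$, with the following property. For each letter $e$ of each stage $s$, the geodesics
leaving a neighbourhood of $B_e$ reach the section of the next tube, and the Poincar\'e map is
$F_e(z)+\cO(\dist(z,Z_s)^{K_0})$.
\end{prop}

The proof occupies the next two subsections.

\subsection{The network}
We first describe a \emph{switch}, which splits a beam in two. In hyperbolic space consider a
hyperplane $\{y_j=r\sigma\}$ and the point $o=(t_0,r\sigma\bu_j)$. Let $\Xi$ be the totally
geodesic subspace of codimension two which lies in this hyperplane and is orthogonal to
$\partial_t$ at $o$. In cylindrical coordinates about $\Xi$, the metric is
$d\varrho^2+\sinh^2\!\varrho\,d\psi^2+\cosh^2\!\varrho\,g_\Xi$.

Pass to the double cover $\psi\in\R/4\pi\Z$. Replace $\sinh\varrho$ by a function $f$ with
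$f',f''>0$ for $\varrho>0$, equal to $\frac12\sinh\varrho$ near $0$ and to $\sinh\varrho$ for
$\varrho\geq r^2$. Such an $f$ exists because the tangent lines of $\sinh$ are negative at $0$.
The new metric is smooth. Its curvature operator is diagonal, with the negative entries
$-f''/f$, $-(f'/f)\tanh\varrho$ and $-1$ \cite{GT87}.

The switch is the ball of a small radius $\varrho_0$ about $o$ in this space. Attach a thin
neighbourhood of the past axis $\{y=0,\ t<t_0\}$ in the direction $\psi=0$. Attach two copies of
a thin neighbourhood of the future axis in the directions $\psi=\pm\pi$. These radii do not
depend on $r$. A ray which keeps $y_j/r\geq\sigma+w$ goes into one copy, and a ray which keeps
$y_j/r\leq\sigma-w$ goes into the other. Neither meets $\{\varrho\leq r^2\}$, so both see only
the hyperbolic metric.

By \eqref{e:ray}, the rays from the doubled box $2B_e$ satisfy $|y/r-a_e|_\infty\leq10w$ on the
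last unit interval of a tube, in the final coordinates. By \eqref{e:sep}, we can separate them
by successive switches in this interval, first in the coordinate $c$ and then in the coordinate
$p$. The end of the trunk becomes a tree with one leaf for each $e\in\cD\cup\{\out\}$. Likewise,
the rays from $2B_e-(a_e,b_e)$ satisfy $|y/r-\frac12e^{-2t}b_e|_\infty\leq4w$ on the first unit
interval. Reversed switches turn the beginning of the trunk into a tree with one leaf for each
$e\in\cD\cup\{\inn\}$. We take $\varrho_0$ so small that the switches are disjoint, and that
the centres $\frac12e^{-2t}b_e$ move by less than $w$ in each of them.

We join the two ends belonging to the letter $e$ by a hyperbolic isometry $\iota_e$. It is the
translation $y\mapsto y-ra_e$, followed by the time one map of the Killing field
$$
(b\cdot y)(y\cdot\partial_y-\partial_t)-\tfrac12\big(|y|^2+e^{-2t}\big)\,b\cdot\partial_y,
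\qquad b=-rb_e .
$$
Evaluating the momentum of this field as $t\to\infty$, we see that its Hamiltonian in the
coordinates $z$ is $b_e\cdot x+\cO(r^2)$. Hence $\iota_e(z)=z-(a_e,b_e)+\cO(r^2)$. Also
$\iota_e$ preserves $Z_s$, since $a_e$ and $b_e$ lie in the span of $\bu_p$ and $\bu_c$.

For the letters entering a given tube, the sets $\iota_e(2B_e)$ are disjoint. Patching
generating functions, we find a symplectic map $C_r=\mathrm{id}+\cO(r^2)$ with
$C_r\iota_e(z)=z-(a_e,b_e)$ near each $B_e$. Apply Proposition~\ref{p:tune} with $Z=Z_s$. The
curvature stays negative, and the Poincar\'e maps are as stated.

\subsection{Closing the manifold}\label{s:close}
We have built an oriented negatively curved thickening of a finite graph. We claim that all our
rays lie in a compact domain $W$ whose boundary is \emph{$2$-convex}: the sum of its two
smallest principal curvatures is positive.

Consider first $r=0$, when the gluing maps are the identity. Take the balls of radius
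$\varrho_0/2$ in the switches, and join them by thin handles along the axes, as follows. In the
Poincar\'e ball centred at $o$, let $\mathsf z$ be the Euclidean height along an axis and
$\mathsf r$ the distance from it. Replace a small cap $\{\mathsf r\leq\mathsf r_0\}$ of the sphere
by the neck
$$
\mathsf z=\mathrm{const}-2\sqrt{\alpha(\mathsf r-\alpha)},\qquad\alpha\leq\mathsf r\leq\mathsf r_0 .
$$
Its Euclidean principal curvatures are some $\kappa>0$, with multiplicity $n-2$, and
$-\kappa/2$. The neck is star-shaped about $o$, so it is also $2$-convex for the hyperbolic
metric. For small $\alpha$ the corner at $\mathsf r=\mathsf r_0$ is convex. Continue the neck by
a handle whose radius is $\alpha$ times a positive function of $t$ with bounded derivatives. It
has $n-2$ principal curvatures of order $1/\alpha$ and one which is bounded. Rounding the
junctions gives a $2$-convex boundary.

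For small $r>0$ we keep the spheres about $o$ near each $\Xi$. They are strictly convex, because
the smoothed double cover is a Hadamard manifold. Elsewhere the boundary and the metric change
by $o(1)$ in $C^2$. The rays stay within $\cO(r)$ of the axes. This proves the claim. The domain
$W$ is an oriented handlebody with handles of index $0$ and $1$.

Let $f$ be the signed distance to $\partial W$, negative inside. By $2$-convexity there is a $C$
such that $\operatorname{tr}_\Pi\operatorname{Hess}f+C|\nabla^\Pi f|^2\geq0$ near $\partial W$,
for all $2$-planes $\Pi$. Here $\nabla^\Pi f$ is the projection of $\nabla f$ on $\Pi$. The
metric $e^{2\chi(f)}g$ has the sectional curvatures
$$
e^{-2\chi}\Big(\operatorname{sec}(\Pi)-\chi'\operatorname{tr}_\Pi\operatorname{Hess}f
-\chi''|\nabla^\Pi f|^2-\chi'^2\big(1-|\nabla^\Pi f|^2\big)\Big).
$$
Choose $\chi$ vanishing outside a thin collar which avoids the rays, with $\chi''\geq C\chi'\geq0$
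and $\chi=-\log|f|+\mathrm{const}$ near $f=0$. The new metric is complete and negatively curved.
Up to a constant factor, its end has the form $du^2+e^{2u}g_1(u)$, where the metrics $g_1(u)$ on
$\partial W$ converge smoothly as $u\to\infty$.

Let $\Gamma$ be a torsion-free cocompact arithmetic lattice of simplest type in $SO_0(n,1)$. High
powers of suitable elements generate a classical Schottky subgroup $\Gamma_1$ of the same rank as
$\pi_1(W)$. Then $\Gamma_1\backslash\mathbb H^n$ is diffeomorphic to the interior of $W$. Its end
is $du^2+e^{2u}g_2(u)$, with $g_2(u)$ smoothly convergent. Interpolate from $g_1$ to $g_2$ over
$u\in[U,2U]$, using a fixed cutoff in $u/U$. The curvature there tends to $-1$ as $U\to\infty$.
Fix such a large $U$.

By the theorem of Bergeron, Haglund and Wise \cite{BHW11}, geometrically finite subgroups of
$\Gamma$ are separable. By Scott's criterion \cite{Sc78}, the compact part $\{u\leq3U\}$ of
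$\Gamma_1\backslash\mathbb H^n$ then embeds in a finite cover of $\Gamma\backslash\mathbb H^n$.
We replace this part by our handlebody, and rescale by the constant factor above. This proves
Proposition~\ref{p:manifold}.\hfill$\square$

\medskip
From now on $r$ is fixed, $h=r^2\h$ and $P_0=-h^2\Delta_{g_0}-1$. Let $\Sigma\subset M$ be the
union of the following geodesic segments, each running from one section to the next: those
leaving $Z_s\cap B_e$, for the digits $e$ of stage $s$, and those leaving the centres of $B_\inn$
and $B_\out$. This compact set is a finite union of smooth images of boxes of dimension at most
$5$. In a link it consists of one geodesic, which is the axis $\{y=0\}$ over $J_+$. The fixed
point $\cK_0$ defines the closed geodesic $\gamma$.

\section{Small potentials as quantum gates}\label{s:gates}

Consider a link. Let $rY_t(z)$ be the position at time $t\in J_+$ of the ray with final
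coordinates $z$. We describe free solutions over $J_+$ by their data on the section of the link.
Lemma~\ref{l:xray} applies near $z=0$, since the dilation preserves coordinate subspaces.

\begin{prop}\label{p:gate}
Let $J'\subset J_+$ be an interval, $N\geq1$, and $Z$ the phase space of a set of modes with
$\dim Z<d$. Let $\h^{1/4}\leq\rho\leq\h^c\delta$ and $\delta\leq\h^c$, with $c>0$. Let $\cS$ be a
set of points of size $o(1)$, such that $|Y_t(z)-Y_t(z')|\geq3\delta$ on $J_+$ whenever
$z,z'\in\cS$ lie in different translates of $Z$.

For every real $a\in\delta^KS_\delta(\R^{2d})$ there is a real potential $V\in\delta^KS_\delta$,
supported in $\{t\in J',\ \dist(y/r,Y_t\cS)\leq\delta\}$, with the following property. If $v$ is
bounded in $L^2$ and concentrated within $\rho$ of $\cS$, then $(P_0+V)u=\cO(\h^N)$ has a
microlocal solution with data $v$ before $J'$ and data $e^{i\Op(a)/\h}v$ after $J'$. This solution
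is $\cO(\h^N)$ at distance more than $C\delta$ from the rays of $\cS$.
\end{prop}

\begin{proof}
Conjugate $P_0$ to $\h D_{x_0}$ near the axis, with variables $(x_0,\xi_0,z)$. A potential
$V\in\delta^jS_\delta$ becomes, after a fixed microlocal cutoff, a selfadjoint operator
$\mathsf V$. Modulo $\delta^{j+1}S_\delta$, its symbol is the pullback $V^\sharp$ of $V$. The
integral $\int V^\sharp(x_0,0,z)\,dx_0$ is a transform $IV(z)$ as in Lemma~\ref{l:xray}.

Let $I_0$ be the interval of $x_0$ which corresponds to $J'$ on the axis. We place the potentials
over the middle third of $J'$. Let $\theta(x_0)$ pass from $0$ to $1$ inside $I_0$, and let $N'$
be large. For $j\geq K$ we construct real $V_j\in\delta^KS_\delta$ and boundedly invertible $E_j$
such that
\begin{equation}\label{e:iter}
E_j^*(\h D_{x_0}+\mathsf V_j)E_j=\Op(\xi_0+n_j+e_j)+\cO_{L^2\to L^2}(\h^N).
\end{equation}
Here $e_j\in\delta^jS_\delta$ and $n_j=n_j(x_0,z)\in\delta^KS_\delta$ are real and supported over
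$I_0$, and $n_j$ vanishes to order $N'$ on $\R\times\cS$. We start with $V_K=0$, $n_K=0$,
$E_K=e^{i\theta(x_0)\Op(a)/\h}$ and $e_K=\theta'a$.

Given \eqref{e:iter}, apply Lemma~\ref{l:xray} on each translate of $Z$ to
$f=-\int e_j(x_0,0,z)\,dx_0$. The resulting potentials have disjoint supports. Let
$V'\in\delta^jS_\delta$ be their sum, and $e'=e_j+V'^\sharp$. Then
$n'(z)=\int e'(x_0,0,z)\,dx_0$ vanishes to order $N'$ on $\cS$. Taylor's formula in $\xi_0$ and an
integration in $x_0$ give
$$
e'=\theta'(x_0)\,n'(z)-\partial_{x_0}\mathsf g(x_0,z)-2\xi_0\,\mathsf c ,
$$
with real $\mathsf g\in\delta^jS_\delta$ and $\mathsf c\in\delta^{j-1}S_\delta$ supported over
$I_0$, and $\xi_0\mathsf c\in\delta^jS_\delta$. Put
$$
V_{j+1}=V_j+V',\qquad n_{j+1}=n_j+\theta'n',\qquad
E_{j+1}=E_j\,e^{i\Op(\mathsf g)/\h}\,\big(1+\Op(\mathsf c)\big).
$$
To first order, the two new factors add $\partial_{x_0}\mathsf g+2\xi_0\mathsf c$ to the symbol.
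The operation $\frac i\h[\,\cdot\,,\cdot\,]$ maps $\delta^iS_\delta\times\delta^jS_\delta$ to
$\delta^{i+j-2}S_\delta$. As $j\geq K\geq3$, all the other new terms, including those from
conjugating $\mathsf V'$ by $E_j$, lie in $\delta^{j+1}S_\delta$. This is \eqref{e:iter} for $j+1$.
We stop when $\delta^j\leq\h^N$.

If $\chi\in S_\rho$ is a cutoff to the $3\rho$-neighbourhood of $\cS$, then
$n_j\chi\in(\rho/\delta)^{N'}S_\rho$. So $\Op(n_j)v=\cO(\h^N)$ for large $N'$, and
$u=E_j(1\otimes v)$ solves the equation. The operator $E_j$ is microlocally the identity before
$I_0$ and $e^{i\Op(a)/\h}$ after it. The expansions of its commutators with cutoffs of class
$S_\delta$ are local, which gives the last assertion.
\end{proof}

\section{Quasimodes of polynomial width: proof of Proposition~\ref{p:main}}\label{s:quasi}

For $s\neq0$, let $\Gamma_s\subset\Sigma$ be the set of points of the trunk $s$ with $t\in J_+$
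which lie on geodesics of $\cK_s$. Put
$$
\cU_\h=\big\{\dist(\cdot,\Sigma)<\zeta^{\eta/2}\big\}\setminus
\bigcup_{s\neq0}\big\{\dist(\cdot,\Gamma_s)\leq\zeta^{3/q}\big\}.
$$
Let $\cU'_\h\subset\cU_\h$ be defined in the same way with $\frac12\zeta^{\eta/2}$ and
$2\zeta^{3/q}$. Since $K=k+1$, the following statement contains Proposition~\ref{p:main}.

\begin{prop}\label{p:quasi}
Let $N\geq1$, and choose an interval $J'\subset J_+$ in each link. There are a real potential
$V\in\delta_1^KS_{\delta_1}+\delta_2^KS_{\delta_2}$ and a normalized state $u$ such that
$(P_0+V)u=\cO(\h^N)$, and $u=\cO(\h^N)$ with two derivatives outside $\cU'_\h$. The support of $V$
lies in the links, over $J'$ and within $C\zeta^\eta$ of the axis. It does not meet $\Sigma$.
\end{prop}

\begin{proof}
\emph{Passage through a stage.} Fix $s$ and $\bo$. By Lemma~\ref{l:model}(a),
Proposition~\ref{p:manifold} and Lemma~\ref{l:exp}(a), the transfer operator of each letter has
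the form $\widehat F_ee^{i\Op(\beta_e)}$ on our states, with $\beta_e\in S_{\zeta^\eta}$. The
partial products of the word have norm at most $\zeta^{-1-\eps}$. By the exact Egorov theorem and
Lemma~\ref{l:exp}(b), the transfer operator of the whole word is
$$
\widehat F_{s,\bo}\,e^{i\Op(\beta_{s,\bo})},\qquad
\beta_{s,\bo}\in|\log\h|S_{\delta_2}\ \text{ real}.
$$
By \eqref{e:model}, free propagation from the link before stage $s$ to the link after it maps
$$
v_s=\sum_\bo e^{-i\alpha_{s,\bo}}e^{-i\Op(\beta_{s,\bo})}\,T(y_s^\bo)\Phi_s^\bo
\qquad\text{to}\qquad
v_{s+1}^-=\sum_\bo T(y_{s+1}^\bo)\Phi_{s+1}^\bo ,
$$
modulo $\cO(\h^\infty)$. Both sums run over the labels of the excursions open during stage $s$.
The pieces are microlocally disjoint, so these states have norm $1+\cO(\h^\infty)$.

\emph{Passage through a link.} We now turn $v_s^-$ into $v_s$ by a bounded number of operators
$e^{i\Op(a)/\h}$. Consider an excursion of scale $\delta$ whose block has just ended. Its
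displacement $y^\omega$ points along $\xi_c$. By Lemma~\ref{l:model}(d) there is a function
$f(\xi_p)\in\delta^KS_\delta$ which equals this displacement near the pieces with label $\omega$,
for every $\omega$. The symbol $a=-x_cf(\xi_p)$, cut off outside a fixed ball, translates each
piece by $-y^\omega$. This erases the displacement. In the same way, for an excursion whose block
is beginning, a symbol $a=-\xi_cf(x_p)$ translates each piece by $y^\omega$.

After these operations, the state is $\sum_\bo T(y_s^\bo)\Phi_s^\bo$ except for constant phases,
which depend on the old and the new labels. Pieces which differ in any of these labels are
$3\delta_2$-separated. On each piece take the symbol $\h(\mathrm{const}-\beta_{s,\bo})$, with a
suitable constant in $[0,2\pi)$, and patch these by cutoffs in $S_{\delta_2}$. The result $a$ lies
in $\delta_2^KS_{\delta_2}$, because $m>11K/10$. The operator $e^{i\Op(a)/\h}$ then produces $v_s$.

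We realize these operators one after the other by Proposition~\ref{p:gate}, in disjoint
subintervals of $J'$, with $Z=\tZ_s$. At the scale $\delta_1$ we take $\cS\subset\tZ_s$ and
$\rho=2\zeta^{20\eps}$. At the scale $\delta_2$ we take $\cS$ in the translates of
Lemma~\ref{l:model}(c), and $\rho=2\zeta^{6/5}$. In both cases $\cS$ consists of the points within
$\rho$ of the set where the state is concentrated. By genericity,
\begin{equation}\label{e:bilip}
|Y_t(z)-Y_t(z')|\geq c\,|z-z'|
\end{equation}
whenever $z-z'$ makes a small angle with a coordinate subspace of dimension at most $d$. With
Lemma~\ref{l:model}(c), this gives the separation required in Proposition~\ref{p:gate}. With
Lemma~\ref{l:model}(b), it gives $|Y_t(z)|\geq c\zeta^{1/q}\gg\delta_1$ on $\cS$. So the sum $V$ of
all the potentials vanishes near $\Sigma$.

\emph{Assembling the quasimode.} We now have a cyclic chain of $\cO(|\log\h|)$ microlocal solutions,
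one for each passage from a section to the next, and consecutive solutions have the same data. Glue
them by a partition of unity in $t$ near each section. The commutator terms cancel, and we obtain
$u$ with $(P_0+V)u=\cO(\h^N)$. Each link is crossed once, so $\|u\|\geq c$, and we may normalize.

By Lemma~\ref{l:model}(a),(b), $u$ is negligible at distance more than $C\zeta^\eta$ from $\Sigma$.
The bound \eqref{e:bilip} also holds in the trunks, since $r$ is small. As $\cK_s\subset\tZ_s$,
Lemma~\ref{l:model}(a) then shows that $u$ is negligible within $c\zeta^{1/q}$ of $\Gamma_s$.
\end{proof}

\section{Scarred eigenfunctions: proof of Theorem~\ref{t:main}}\label{s:eigen}

\subsection{From quasimodes to eigenfunctions}
We construct smooth metrics $g_j$, conformal to $g_0$ and equal to $g_0$ near $\Sigma$. In each
link, fix intervals $J'_j\subset J_+$ which shrink to a point as $j\to\infty$. Suppose that
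$g_{j-1}$ is given. Choose successively large integers $N^{(1)}\ll N^{(2)}\ll N^{(3)}$, with
$N^{(1)}\geq2j+n$. Apply Proposition~\ref{p:quasi} with the intervals $J_j'$ and
$N=N^{(3)}+1$. We take $\h=\h_j$ very small. In particular $g_{j-1}=g_0$ near $\cU_\h$, and the
potential $V=V_j$ satisfies $\|V_j\|_{C^1}\leq\delta_1$.

\emph{A conformal factor.} If $g'=\Omega^2g_{j-1}$ and $\Omega_1=\Omega^{(n-2)/2}$, then
$$
\Omega^{(n+2)/2}\,(-h^2\Delta_{g'}-1)\,\Omega_1^{-1}
=-h^2\Delta_{g_{j-1}}+h^2\,\frac{\Delta\Omega_1}{\Omega_1}-\Omega^2 .
$$
We solve $\Omega^2=1-V+h^2\Delta\Omega_1/\Omega_1$ up to $\cO(h^N)$ by iteration. Each step gains
$h^2\delta_2^{-2}$. The function $\Omega-1$ is supported in $\operatorname{supp}V$ and tends to $0$
in $C^k$. The state $\Omega_1^{-1}u$ is an $\cO(h^N)$ quasimode of $g'$.

\emph{Moving the other eigenvalues.} Let $b_0\in S_\zeta$ take values in $[0,1]$, vanish on
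$\cU'_\h$ and equal $1$ outside $\cU_\h$. A truncated Neumann series gives $b_1$, supported in
$\operatorname{supp}b_0$, with
$$
b_1-\tfrac{n-2}4\,h^2\Delta_{g'}b_1=b_0+\cO(h^{N^{(1)}}).
$$
Let $b$ be $b_1$ multiplied by a cutoff at the scale $h^{N^{(1)}}$ which vanishes near $\Sigma$.
Consider the metrics $g^\sigma=e^{2\sigma b}g'$ for $0\leq\sigma\leq h^{N^{(2)}}$. By the choice of
$N^{(2)}$ we have $\|\sigma b\|_{C^{j+k}}\leq h^{N^{(1)}}$. The quasimode is negligible on
$\operatorname{supp}b$. So for every $\sigma$, the operator $-h^2\Delta_{g^\sigma}$ has an eigenvalue
in the window $|E-1|\leq h^{N^{(3)}}$.

The eigenvalues form analytic branches $E(\sigma)$, and $\cO(h^{-n})$ of them meet the window. If
$\phi$ is the normalized real eigenfunction of a branch, then in the window
\begin{equation}\label{e:hadamard}
E'=-2E\int b\,\phi^2+\frac{n-2}2\,h^2\int\phi^2\Delta b=-2\int b_0\,\phi^2+\cO(h^{N^{(1)}}).
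\end{equation}
Here the cutoff near $\Sigma$ is harmless. It acts on a set of volume $\cO(h^{(n-5)N^{(1)}})$, on
which $\Delta b=\cO(h^{-2N^{(1)}})$, and $\phi^2=\cO(h^{-n})$.

Exclude the finitely many $\sigma$ at which two of these branches cross without being identical.
Suppose that, for all other $\sigma$, every branch in the window has $E'\leq-h^{N^{(1)}}$. Then each
branch stays in the window for a time at most $2h^{N^{(3)}-N^{(1)}}$. These times cannot cover
$[0,h^{N^{(2)}}]$ if $N^{(3)}>N^{(1)}+N^{(2)}+n$. So for some $\sigma$ which we have not excluded,
a branch in the window has $E'>-h^{N^{(1)}}$. The derivative is the same on the whole eigenspace
$\mathcal E_j$. By \eqref{e:hadamard},
\begin{equation}\label{e:conc}
\|\phi\|_{L^2(M\setminus\cU_\h)}\leq h^j\|\phi\|\qquad\text{for all }\phi\in\mathcal E_j .
\end{equation}
We put $g_j=g^\sigma$.

\emph{The limit.} By taking $\h_j$ small, we can make $\|g_j-g_{j-1}\|_{C^k}$ as small as we like.
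So $g_j$ converges in $C^k$ to a negatively curved metric $g$, arbitrarily close to $g_0$. The
factors $e^{2\sigma b}$ converge in $C^\infty$, and the supports of the $V_j$ shrink to one point in
each link. This gives (i). The metrics $g$ and $g_0$ agree to order $k$ on $\Sigma$, so $\gamma$ is a
closed geodesic of $g$.

An isolated eigenvalue and its spectral projector are stable under small changes of the metric. We
choose all the later perturbations so small that $g$ has a normalized eigenfunction within $1/j$ in
$L^2$ of some normalized real $\phi_j\in\mathcal E_j$, with eigenvalue $h_j^{-2}(1+o(1))$. It remains
to study a semiclassical measure $\mu_{sc}$ of the sequence $(\phi_j)$.

\subsection{The weight of the scar}\label{s:weight}
Replace $\phi_j$ by $\Omega_1\phi_j$. By \eqref{e:conc} and elliptic estimates,
$(P_0+V_j)\phi_j=\cO(\h^\infty)$, and $\phi_j=\cO(\h^\infty)$ outside $\cU_\h$. For a fixed symbol
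$a$ we have $\|[V_j,\Op(a)]\|\leq C\h\delta_1$. Hence, with $p_0$ the symbol of $P_0$,
\begin{equation}\label{e:flux}
\la\Op(\{p_0,a\})\phi_j,\phi_j\ra=\cO(\delta_1).
\end{equation}
So $\mu_{sc}$ is invariant under the flow of $g_0$, and it is carried by the geodesics contained in
$\Sigma$. The wavefront set of $(\phi_j)$ also lies over $\Sigma$, and it is invariant away from the
limit points of the supports of the $V_j$.

A geodesic contained in $\Sigma$ follows a sequence of letters, forwards or backwards. If it meets a
link, it is the geodesic through the axis of that link. This geodesic is heteroclinic from the fixed
point $0\in\cK_s$ to $0\in\cK_{s+1}$. Otherwise it follows a sequence of digits of one stage. It then
belongs to $\cK_s$, because in negative curvature two geodesics at bounded distance in the universal
cover coincide. Thus $\mu_{sc}$ is carried by the orbits of the sets $\cK_s$ and their reversals.
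This proves (iii).

Since $\phi_j$ is real, it is enough to consider the forward direction. Let $v^s$ be the data of
$\phi_j$ on the section of the trunk $s$. Its wavefront set lies in the union of $\cK_s$ and the two
heteroclinic orbits. The state $v^s$ is the orthogonal sum of its parts in the digit boxes and in
$B_\out$. It is also the orthogonal sum of the images of the former parts and of the wave coming from
the preceding link. By unitarity, the entering and the leaving waves have the same square norm.

The square norm of the data is also conserved across a link, up to $\cO(\delta_1)$. To see this,
apply \eqref{e:flux} to a cutoff near the forward axis. The terms supported away from the axis are
$\cO(\delta_1)$, again by \eqref{e:flux}, since their trajectories leave $\Sigma$. Let $\mathsf f_j$
be this common flux.

Let $F$ be the return map of the trunk $s$, on small neighbourhoods of the sets $Z_s\cap B_e$, $e$ a
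digit. It is $C^1$-close to the affine maps there. By Egorov's theorem and the sharp G\aa rding
inequality in $S_{\h^{1/4}}$, the functional $a\mapsto\la\Op(a)v^s,v^s\ra$ is positive and is
transported by $F$, up to errors $\cO(\h^{1/2})$. At each step a mass $\mathsf f_j+\cO(\delta_1)$
enters, and the same mass leaves.

Let $s\neq0$, and take $l$ with $\mu^{-l}\asymp\zeta^{4/q}$. Then $(2\Lambda)^l\leq\zeta^{-5}$, so
products of fixed cutoffs transported by up to $l$ iterates of $F^{\pm1}$ lie in $S_{\h^{1/4}}$. The
points which stay in the domain of $F$ for $l$ steps in both directions are within
$C(\mu/2)^{-l}=o(\zeta^{3/q})$ of $\cK_s$. They carry a negligible mass, because $\phi_j$ is negligible
within $\zeta^{3/q}$ of $\Gamma_s$. All other points have entered, or will leave, within $l$ steps.
Hence
$$
\|v^s\|^2\leq(2l+2)\,\mathsf f_j+o(1)\leq C_1|\log\zeta|\,\mathsf f_j+o(1).
$$

Now let $s=0$. In the preceding link, $\phi_j$ is negligible at distance more than $\zeta^{\eta/2}$
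from the axis. Using this at two different times, we see that the entering wave is concentrated within
$C\zeta^{\eta/2}$ of the heteroclinic orbit. Its first $\lfloor\eta|\log\zeta|/(4q_0\log\mu)\rfloor$
images under $F$ therefore stay in the domain of $F$. They are disjoint, since the entry point is not
in the range of $F$. Hence
$$
\|v^0\|^2\geq\frac{c_1}{q_0}|\log\zeta|\,\mathsf f_j-o(1).
$$
The constants $C_1$ and $c_1$ depend only on $k$ and $n$.

One passage through a trunk has length $20+\cO(r)$ if $s\neq0$, and $L_0+\cO(r)$ if $s=0$. Therefore
$$
1-\mu_{sc}(\gamma)\leq C_2\,\frac{q_0}{L_0}\,\mu_{sc}(\gamma),
$$
with $C_2$ depending only on $k$ and $n$. By Lemma~\ref{l:tubes}(b), we can choose the trunk of the
pause so that $C_2q_0/L_0\leq\vartheta$. This proves (ii), and Theorem~\ref{t:main}.\hfill$\square$

\end{document}
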